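\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\begin{document}
\title[Sharp Dynamical Bounds for Quasicrystals]{Sharp Dynamical Bounds for One-Dimensional Quasicrystals at Every Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
2020 AMS Subject Classification: 81Q10, 47B36, 68R15\\
Key words: Schr\"odinger operators, Sturmian potentials, transport exponents

\begin{abstract}
We determine the upper transport exponents of Sturmian Schr\"odinger operators for every coupling, every rotation number, and every phase, with or without time averaging. At any coupling, the whole wavepacket spreads with an exponent less than one if and only if the continued fraction denominators of the rotation number grow at most exponentially. For almost every rotation number the exponents have a common value that depends only on the coupling. We find the order of its distance from one at weak coupling and its exact asymptotics at strong coupling.
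\end{abstract}

\section{Introduction}

The subject of this paper is the speed at which a quantum particle spreads through a one-dimensional quasicrystal. The model is the operator on $\ell^2(\Z)$ given by
$$
Hu(n) = u(n+1) + u(n-1) + \lambda v_{\alpha,\theta}(n) u(n), \qquad v_{\alpha,\theta}(n) = \chi_{[1-\alpha,1)}(n\alpha + \theta \bmod 1),
$$
with coupling $\lambda > 0$, irrational rotation number $\alpha \in (0,1)$, and phase $\theta \in [0,1)$. We write $a_1, a_2, \ldots$ for the continued fraction coefficients of $\alpha$ and $p_k/q_k$ for its convergents, so that $q_{-1} = 0$, $q_0 = 1$, and $q_{k+1} = a_{k+1} q_k + q_{k-1}$.

These operators have purely singular continuous spectrum \cite{bist,dkl}. Killip, Kiselev, and Last \cite{kkl} bounded the spreading of a fixed fraction of the wavepacket in the Fibonacci case $\alpha = (\sqrt5 - 1)/2$, for $\theta = 0$ and $\lambda > 8$. Damanik \cite{d} treated $\lambda > 20$, all phases, and all $\alpha$ in the full measure set $\mathcal{E}$ of those irrationals for which $q_k + 1 \le B^k$, $k \in \N$, with some $B$. He showed that, on time average, a fixed fraction of the wavepacket stays within distance $O(T^{p(\lambda,\alpha)})$, where $p(\lambda,\alpha) = 6 \log B / \log \frac{\lambda - 8}{3}$.

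Later work addressed the whole wavepacket. In the Fibonacci case, Damanik and Tcheremchantsev \cite{dt2,dt3} obtained upper bounds at large coupling, and Damanik and Gorodetski \cite{dg1} obtained a lower bound at small coupling. Damanik, Gorodetski, and Yessen \cite{dgy} expressed the time-averaged upper transport exponents of that model through the trace map for all $\lambda > 0$; see also \cite{dlly}. Other rotation numbers were studied at large coupling by Marin \cite{m} and by Damanik, Gorodetski, Liu, and Qu \cite{dglq}, who also pointed out gaps in \cite{m}. The paper \cite{dglq} is the closest to ours. It finds the large coupling asymptotics when $(a_k)$ is constant, proves a one-sided asymptotic bound for almost every $\alpha$, and asks whether that bound is exact. In \cite[Section~6]{dg2} it is asked which transport exponents are, for given $\lambda > 0$, invariant under the Gauss map and almost everywhere constant in $\alpha$.

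We need some notation. Let $\psi_t = e^{-itH} \delta_1$ and
$$
P(N,t) = \sum_{|n| > N} |\psi_t(n)|^2, \qquad \langle f \rangle_T = \frac{2}{T} \int_0^\infty e^{-2t/T} f(t) \, dt.
$$
The upper transport exponents are
$$
\alpha_u^+ = \lim_{\nu \to \infty} \limsup_{t \to \infty} \frac{\log \sum_n |n|^\nu |\psi_t(n)|^2}{\nu \log t}
$$
and $\alpha_u^-$, which is defined with $\liminf$ in place of $\limsup$. Replacing the moments by their time averages gives $\tilde\alpha_u^\pm$. Let $x_k(E)$ be the discriminant of the $q_k$-periodic operator obtained by replacing $(\alpha,\theta)$ with $(p_k/q_k,0)$, and put
$$
d_k = \min \{ |x_k'(E)| : x_k(E) = 0 \}.
$$
Finally, let
$$
\gamma^+ = \limsup_{k \to \infty} \frac{\log q_k}{\log d_k}, \qquad \mathcal{L}^+ = \limsup_{k \to \infty} \frac{\log q_k}{k},
$$
and let $\gamma^-$, $\mathcal{L}^-$ be the corresponding lower limits. Thus $\alpha \in \mathcal{E}$ if and only if $\mathcal{L}^+ < \infty$.

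We prove the following three theorems.

\begin{theorem}\label{main}
Let $\lambda > 0$ and let $\alpha \in (0,1)$ be irrational.\\
{\rm (a)} For every $\theta$, we have $\alpha_u^+ = \tilde\alpha_u^+ = \gamma^+$ and $\alpha_u^- = \tilde\alpha_u^- = \gamma^-$. For every $\gamma > \gamma^+$, there are $\delta, t_0 > 0$, independent of $\theta$, such that
\begin{equation}\label{confine}
P(t^\gamma,t) \le e^{-t^\delta} \quad \text{for } t \ge t_0.
\end{equation}
If $\gamma < \gamma^+$, no such bound holds for any $\theta$.\\
{\rm (b)} With universal constants $c, C > 0$,
\begin{equation}\label{twosided}
c \, \frac{\log(1+\lambda^2)}{\mathcal{L}^\pm} \le \frac{1}{\gamma^\pm} - 1 \le C \, \frac{\log(1+\lambda^2)}{\mathcal{L}^\pm}.
\end{equation}
In particular, $\gamma^- > 0$ always, and $\gamma^+ < 1$ if and only if $\alpha \in \mathcal{E}$.
\end{theorem}

\begin{theorem}\label{typical}
For every $\lambda > 0$, the numbers $\gamma^\pm$ are invariant under the Gauss map $\alpha \mapsto 1/\alpha \bmod 1$. There is $\gamma(\lambda) \in (0,1)$ such that $\gamma^+ = \gamma^- = \gamma(\lambda)$ for Lebesgue almost every $\alpha$.
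\end{theorem}

\begin{theorem}\label{strong}
Let $m_k$ be the largest size of a set of pairwise non-adjacent indices $j \le k$ with $a_j = 1$. For every irrational $\alpha \in (0,1)$,
$$
\lim_{\lambda \to \infty} \gamma^+ \log \lambda = \limsup_{k \to \infty} \frac{\log q_k}{k - m_k}, \qquad \lim_{\lambda \to \infty} \gamma^- \log \lambda = \liminf_{k \to \infty} \frac{\log q_k}{k - m_k}.
$$
For almost every $\alpha$, both limits equal $\pi^2/(12 \log \varphi)$, where $\varphi = (1+\sqrt5)/2$.
\end{theorem}

\noindent\textit{Remarks.} (a) Compared with \cite{d}, Theorem~\ref{main} needs no assumption on $\lambda$, controls the entire wavepacket at all large times, and has the optimal exponent for such a bound. In the range treated there, $\gamma^+ \le p(\lambda,\alpha)/3$. The hypothesis $\alpha \in \mathcal{E}$ turns out to be necessary and sufficient for \eqref{confine} to hold with some $\gamma < 1$.\\[1mm]
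(b) For $\alpha \in \mathcal{E}$, \eqref{twosided} shows that $1 - \gamma^\pm$ is of exact order $\lambda^2$ as $\lambda \to 0$. In the Fibonacci case the bound $1 - \tilde\alpha_u^\pm \le C\lambda^2$ is due to \cite{dg1}. We know of no earlier proof of the opposite bound, or of the formula for $\alpha_u^-$, even in that case.\\[1mm]
(c) Theorem~\ref{typical} answers the question of \cite{dg2} for the upper transport exponents. Theorem~\ref{strong} answers the question of \cite{dglq} affirmatively. The count $m_k$ and the inequality $\limsup_{\lambda \to \infty} \tilde\alpha_u^+ \log\lambda \le \pi^2/(12\log\varphi)$ for almost every $\alpha$ come from that paper.\\[1mm]
(d) The formula for $\gamma^\pm$ extends the Fibonacci formula of \cite{dgy}, but the proof uses no hyperbolic dynamics. We work with a Gram determinant of solutions, whose role as a time scale goes back to Jitomirskaya and Last \cite{jl} and to \cite{kkl}. The main new steps are a gain in this determinant at every scale (Proposition~\ref{gain}), a duality that reverses the continued fraction (Proposition~\ref{dual}), and a lower bound without time averaging (Proposition~\ref{lower}).\\[1mm]
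(e) We do not determine the growth exponent of an individual moment, or the optimal exponent for a fixed fraction of the wavepacket. For these, $\gamma^+$ is only an upper bound.

\medskip

The paper proceeds as follows. Section~2 introduces the tools. Section~3 estimates $d_k$, and Section~4 shows that $d_k/q_k$ is almost supermultiplicative in the continued fraction. In Section~5 we locate the front of the wavepacket. The three theorems are deduced in Section~6.

\section{Sturmian Words and Gram Matrices of Solutions}

This section collects the combinatorial and algebraic facts used later. Throughout, $c, C$ denote positive universal constants, while $c_\lambda, C_\lambda$ may depend on $\lambda$ but not on $\alpha$ or $\theta$. Their values may change from line to line.

Call a finite word \emph{admissible} if it occurs in $v_{\alpha,\theta}$. This does not depend on $\theta$. The standard words
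$$
s_0 = 0, \qquad s_1 = 0^{a_1 - 1} 1, \qquad s_{k+1} = s_k^{a_{k+1}} s_{k-1} \quad (k \ge 1)
$$
have length $|s_k| = q_k$, and $q_{k+2} \ge 2 q_k$. We use three well-known properties; see \cite{dl} and \cite[Chapter~2]{loth}.
\begin{itemize}
\item[(S1)] For $k \ge 2$, $s_{k-1}$ is a prefix of $s_k$, and the words $s_k s_{k-1}$ and $s_{k-1} s_k$ agree except in their last two letters.
\item[(S2)] For $k \ge 1$, $v_{\alpha,\theta}$ is a concatenation of blocks $s_k^j s_{k-1}$ with $j \in \{a_{k+1}, a_{k+1} + 1\}$.
\item[(S3)] The sequence $v_{p_k/q_k,0}$ is a shift of $\ldots s_k s_k s_k \ldots$.
\end{itemize}

\begin{lemma}\label{words}
Let $L$ be an integer with $q_k \le L < q_{k+1}$, $k \ge 3$. Put $m = \lfloor L/q_k \rfloor$ and $w_L = s_k^{m+1}$.\\
{\rm (a)} Every admissible word of length $4L$ contains $w_L$.\\
{\rm (b)} Every admissible word of length at most $L$ is a concatenation of at most four subwords of $w_L$.
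\end{lemma}

\begin{proof}
Note that $m \le a_{k+1}$ and $L < |w_L| \le 2L$. Since $q_{k-1} \ge 2$, the word $s_{k-1} s_k$ begins with $s_k$, by (S1). Hence an occurrence of $s_k^{j+1}$ starts at each block $s_k^j s_{k-1}$ in (S2). The starting points of $w_L$ therefore have gaps at most $m q_k + q_{k-1} \le 2L$, which gives (a).

Each block is longer than $L$ and is a prefix of $s_k s_k \ldots$. So a word as in (b) splits into at most two subwords of $s_k s_k \ldots$. As $L \le 2 m q_k$, each of these splits into at most two words of length at most $m q_k$, and these occur in $w_L$.
\end{proof}

For a word $w = w(1) \ldots w(n)$, consider the equation
\begin{equation}\label{eve}
u(j+1) + u(j-1) + \lambda w(j) u(j) = z u(j).
\end{equation}
The transfer matrix $M(w) = M(w,z)$ maps $(u(1),u(0))^T$ to $(u(n+1),u(n))^T$. Put $M_k = M(s_k)$ for $k \ge 0$, so that $x_k = \tr M_k$, and let
$$
M_{-1} = \begin{pmatrix} 1 & -\lambda \\ 0 & 1 \end{pmatrix}, \qquad J = \begin{pmatrix} 0 & -1 \\ 1 & 0 \end{pmatrix}.
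$$
With $[A,B] = AB - BA$, we have for $k \ge 0$
\begin{equation}\label{comm}
M_{k+1} = M_{k-1} M_k^{a_{k+1}}, \qquad \det [M_{k-1},M_k] = -\lambda^2.
\end{equation}
The second identity is a computation for $k = 0$ and then follows by induction. It is the usual trace invariant \cite{bist}. The transfer matrices of the two single letters also have a commutator of determinant $-\lambda^2$.

For real $z = E$, define the symmetric matrix $Q(w) = Q(w,E)$ by
$$
\eta^T Q(w) \eta = \sum_{j=1}^n u(j)^2, \qquad \eta = (u(1),u(0))^T,
$$
for all real solutions $u$. It does not depend on the last letter of $w$. We have
\begin{equation}\label{qrec}
Q(ww') = Q(w) + M(w)^T Q(w') M(w), \qquad \partial_E M(w) = -M(w) J Q(w).
\end{equation}
The second formula is immediate for one letter, and it extends to all words because $G^{-1} J = J G^T$ when $\det G = 1$.

Our basic quantity is
$$
\omega(w) = \omega(w,E) = \sqrt{\det Q(w,E)}.
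$$
Let $W(i,\cdot)$ be the solution of \eqref{eve} with $W(i,i) = 0$ and $W(i,i+1) = 1$. If vectors $\zeta_1, \ldots, \zeta_n \in \R^2$ satisfy \eqref{eve} for $1 < j < n$, then $\det(\zeta_i,\zeta_j) = \det(\zeta_1,\zeta_2) W(i,j)$. The Cauchy--Binet formula thus gives
\begin{equation}\label{binet}
\omega(w)^2 = \sum_{1 \le i < j \le n} W(i,j)^2, \qquad \det \sum_{j=1}^n \zeta_j \zeta_j^T = \det(\zeta_1,\zeta_2)^2 \, \omega(w)^2.
\end{equation}
It follows that $\omega$ is unchanged if we reverse $w$, if we replace $(\lambda,E)$ by $(-\lambda,-E)$, or if we exchange the two letters and replace $E$ by $\lambda - E$.

Positive semidefinite $2 \times 2$ matrices satisfy
\begin{equation}\label{mink}
\sqrt{\det(X+Y)} \ge \sqrt{\det X} + \sqrt{\det Y}, \qquad \tr(XY) \ge 2 \sqrt{\det X \det Y}.
\end{equation}
Hence $\omega(ww') \ge \omega(w) + \omega(w')$. Words of length two have $\omega = 1$, so $\omega(w) \ge |w|/3$ whenever $|w| \ge 2$.

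\begin{lemma}\label{perturb}
Suppose that $|E| \le 2 + \lambda$, $|z - E| \le 1$, and $|z - E| \, \omega(w,E) \le 1/2$. Then $\|M(y,z)\| \le C_\lambda (1 + \omega(w,E))$ for every subword $y$ of $w$.
\end{lemma}

\begin{proof}
Let $K_z$ be the strictly upper triangular matrix with entries $W(i,j)$, $1 \le i < j \le |w|$, taken at energy $z$. Variation of parameters gives $K_z = K_E + (z-E) K_z K_E$. By \eqref{binet}, the Hilbert--Schmidt norm of $K_E$ is $\omega(w,E)$, so that of $K_z$ is at most $2\omega(w,E)$. If we delete the first and last letter of $y$, the remaining transfer matrix is the identity or has, up to sign, entries of $K_z$ as its entries. The deleted letters cost a factor $C_\lambda$.
\end{proof}

Finally, we split a real $2 \times 2$ matrix as $A = A_+ + A_-$, where $A_+$ is in the span of $I$ and $J$, and $A_-$ is symmetric and traceless. Then $\det A = \|A_+\|^2 - \|A_-\|^2$. For $A \in \SL$, direct computation gives
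\begin{equation}\label{split}
\det(I + A^T A) = 4 \|A_+\|^2, \qquad \det [A, e^{\chi J}] = -4 \sin^2\chi \, \|A_-\|^2.
\end{equation}

\section{Discriminants of the Periodic Approximants}

In this section we estimate
$$
D_k = d_k / q_k
$$
from both sides. The number $2/D_k$ is the largest group velocity at a band center of the $k$-th approximant. Note that $D_0 = 1$.

We begin with an arbitrary word $w$ of length $q \ge 1$. By Floquet theory \cite[Chapter~7]{te}, $x = \tr M(w)$ has $q$ simple real zeros, and $x' \neq 0$ where $|x| < 2$. Let $d(w)$ be the minimum of $|x'|$ over the zeros of $x$.

\begin{lemma}\label{floquet}
{\rm (a)} If $G M(w,E) G^{-1} = e^{\phi J}$ with $G \in \SL$ and $\sin\phi \neq 0$, then for $m \ge 1$,
$$
2 \omega(w^m,E) \le \tr \big( (G^{-1})^T Q(w^m,E) G^{-1} \big) = m \, x'(E)/\sin\phi.
$$
{\rm (b)} For every $E \in \R$, we have $d(w) \le 3 \omega(w^2,E)$.\\
{\rm (c)} Some band of $\{|x| \le 2\}$ has length at least $2/d(w)$ and has an endpoint at which $|x'| \le d(w)$.
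\end{lemma}

\begin{proof}
(a) Let $\tilde Q = (G^{-1})^T Q(w) G^{-1}$. By \eqref{qrec}, $x' = -\tr(e^{\phi J} J \tilde Q) = \sin\phi \, \tr \tilde Q$, and the matrix in (a) is a sum of $m$ rotated copies of $\tilde Q$. The inequality is \eqref{mink}.

(b) Extend $w$ periodically. Differentiating the product of one-step matrices gives
$$
x' = \sum_{i} W(i,i+q), \qquad x'' = 2 \sum_{i<j} W(i,j) W(j,i+q),
$$
where $i,j$ range over $1,\ldots,q$. The Cayley--Hamilton theorem gives $W(i,j+q) = x W(i,j) + W(j,i+q)$. The Pl\"ucker relation for determinants gives
$$
W(i,i+q) W(j,j+q) = W(i,j)^2 + W(i,j+q) W(j,i+q).
$$
Combining these identities with \eqref{binet}, we get
$$
x'^2 - x x'' = \sum_i W(i,i+q)^2 + 2 \sum_{i<j} \big( W(i,j)^2 + W(j,i+q)^2 \big) \le 2 \omega(w^2)^2.
$$

On the other hand, $x'^2 - x x'' = \sum_j x^2/(E - E_j)^2$, where the $E_j$ are the zeros of $x$. Suppose $E$ lies between consecutive zeros $E_1 < E_2$. The logarithm of $|x(E)|/((E - E_1)(E_2 - E))$ is concave there, so this quotient is at least $d(w)/(E_2 - E_1)$. Thus the term of the nearest zero is at least $d(w)^2/4$. Beyond an extreme zero $E_j$, the quotient $|x(E)/(E - E_j)|$ is at least $d(w)$ by monotonicity. Hence $d(w)^2/4 \le 2\omega(w^2)^2$ for all $E$.

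(c) All zeros of $x'$ are real, so $\log|x'|$ is concave in the interior of a band. Starting from a zero of $x$ at which $|x'| = d(w)$, we therefore have $|x'| \le d(w)$ all the way to one of the two band edges. Along the way, $x$ changes by $2$.
\end{proof}

\begin{lemma}\label{step}
For $k \ge 0$, we have $D_{k+1} \le 6(2+\lambda) D_k$. If $a_{k+2} = 1$, then also $D_{k+2} \le 6(2+\lambda) D_k$.
\end{lemma}

\begin{proof}
For $j \ge 1$, let $w = s_k^j s_{k-1}$, or $w = 0^{j-1} 1$ if $k = 0$. Then $M(w) = M_{k-1} M_k^j$. Apart from its last letter, $w$ is a prefix of $s_k^{j+1}$, so $Q(w) \le Q(s_k^{j+1})$.

Let $E$ be a zero of $x_k$ with $|x_k'(E)| = d_k$, and choose $G \in \SL$ with $G M_k G^{-1} = \pm J$. By Lemma~\ref{floquet}(a), $\tilde Q = (G^{-1})^T Q(w) G^{-1}$ satisfies $\tilde Q \le (j+1) d_k I$. By \eqref{comm} and \eqref{split}, $A = G M(w) G^{-1}$ has $\|A_-\| = \lambda/2$, so that $\det(I + A^T A) = 4 + \lambda^2$. Therefore
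$$
\omega(w^2,E) = \sqrt{\det(\tilde Q + A^T \tilde Q A)} \le (j+1) d_k \sqrt{4 + \lambda^2} \le 2 (2+\lambda) |w| D_k.
$$
Lemma~\ref{floquet}(b) yields $d(w)/|w| \le 6(2+\lambda) D_k$. For $j = a_{k+1}$, we have $w = s_{k+1}$. If $a_{k+2} = 1$ and $j = a_{k+1} + 1$, then $w$ is a cyclic permutation of $s_{k+2}$.
\end{proof}

For $\ell \ge 2$, define
$$
\rho(\ell) = \inf \{ \omega(w,E)/|w| : w \text{ admissible}, \ |w| \ge \ell, \ E \in \R \}.
$$
This function is non-decreasing and at least $1/3$.

\begin{lemma}\label{rho}
If $q_k \ge 2$, then $D_k \ge 2\rho(q_k)$. If $\ell \ge \max\{2, q_k/12\}$, then $\rho(\ell) \ge c_\lambda D_k$. In particular, $D_k \ge 2/3$, and $D_n \ge c_\lambda D_k$ for $n \ge k$.
\end{lemma}

\begin{proof}
The first claim is Lemma~\ref{floquet}(a) with $m = 1$. For $j \ge 3$, an admissible word $w$ with $|w| \ge 4q_j$ contains at least $|w|/(8q_j)$ disjoint copies of $s_j^2$, by Lemma~\ref{words}(a). So Lemma~\ref{floquet}(b) gives $\rho(4q_j) \ge D_j/24$. If $k \ge 15$, we take $j = k - 12$, for which $4q_j \le q_k/16$, and apply Lemma~\ref{step}. If $k < 15$, then $D_k \le C_\lambda$ by the same lemma. The last assertions follow, since $D_k = 1$ when $q_k = 1$.
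\end{proof}

The next result is the source of sub-ballistic transport. The relation \eqref{comm} prevents $M_{k-1}$ and $M_k$ from both being close to rotations in one basis. This forces a definite gain in \eqref{mink} at every scale.

\begin{prop}\label{gain}
For $k \ge 10$, we have $D_k \ge \frac23 (1+\lambda^2)^{ck}$.
\end{prop}

\begin{proof}
Fix $E \in \R$ and $k \ge 4$. Let $y$ be the prefix of $s_k$ of length $\ell = q_k - 2 \ge q_k/2$. By (S1), the words $y$, $s_{k-1} y$, and $s_k y$ are all prefixes of $s_k^2$.

Write $Q(y) = \omega(y) G^T G$ with $G \in \SL$. Put $A = G M_{k-1} G^{-1}$, $B = G M_k G^{-1}$, and $\mu = \max\{\|A_+\|, \|B_+\|\}$. Since $[A,B]_- = [A_+,B_-] + [A_-,B_+]$, we get from \eqref{comm} that
$$
\lambda^2 \le \|[A,B]_-\|^2 \le 16 \mu^2 (\mu^2 - 1).
$$
Hence $\mu^4 \ge 1 + \lambda^2/16 \ge (1+\lambda^2)^{1/16}$. By \eqref{split}, one of the words $s \in \{s_{k-1}, s_k\}$ satisfies
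\begin{equation}\label{mugain}
\sqrt{\det \tfrac12 \big( Q(y) + M(s)^T Q(y) M(s) \big)} = \mu \, \omega(y).
\end{equation}

Now let $w$ be admissible with $6q_k \le |w| \le 12 q_k$. By Lemma~\ref{words}(a), $w$ contains $s_k^2$ with at least $q_k$ letters on either side. So we have two decompositions
$$
w = w' \, y \, w'' = (w's) \, y \, w''',
$$
in which the four outer words $w'$, $w''$, $w's$, $w'''$ have length at least $\ell$. Expand $Q(w)$ by \eqref{qrec} in both ways, take the average, and group the two terms that contain $Q(y)$. Then \eqref{mink} and \eqref{mugain} give
$$
\omega(w) \ge \rho(\ell) (|w| - \ell) + \mu \, \omega(y) \ge \rho(\ell) |w| \Big( 1 + \frac{\mu - 1}{24} \Big) \ge \rho(\ell) |w| \, \mu^{1/24}.
$$
Longer words can be cut into pieces of this kind. Since $q_{k+6} - 2 \ge 6 q_k$, we obtain
$$
\rho(q_{k+6} - 2) \ge (1+\lambda^2)^{1/1536} \rho(q_k - 2).
$$
Iterate this and use $D_k \ge 2\rho(q_k)$.
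\end{proof}

At small coupling, Lemma~\ref{step} is too crude to match this bound. We improve it by finding an energy at which all the matrices $M_k$ are uniformly elliptic.

\begin{prop}\label{weak}
There is a universal $\lambda_0 > 0$ such that $D_n \le C (1 + C\lambda^2)^n$ for all $\lambda \le \lambda_0$ and $n \ge 1$.
\end{prop}

\begin{proof}
\textit{Step 1: A nonresonant angle.} We use Khintchine's nested interval argument for lacunary sequences \cite{kh}. Let $I_0 = [0,1]$, and suppose that a closed interval $I_j$ of length $32^{-j}$ has been chosen. At most ten indices $k \ge 0$ satisfy $32^{j-1} \le 2q_k < 32^j$. For each of them, the set of $\xi \in I_j$ with $\mathrm{dist}(q_k \xi,\Z) < 2^{-12}$ lies in one open interval of length at most $32^{-j-1}$. So one of the $32$ equal parts of $I_j$ avoids all these sets, and we call it $I_{j+1}$. In the limit we obtain $\phi_* \in (0,\pi)$ with
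$$
\mathrm{dist}(q_k \phi_*, \pi\Z) \ge 2\delta \quad \text{for all } k \ge 0, \qquad \delta = 2^{-13}\pi.
$$

\textit{Step 2: A recursion for rotation angles.} For $\phi, \chi \notin \pi\Z$, let
$$
\varrho(\chi) = \Big( 1 + \frac{\lambda^2}{4\sin^2\chi} \Big)^{1/2},
$$
and let $h(\phi,\chi)$ be the solution of $\varrho(\chi) \cos h = \cos\phi$ in the component of $\R \setminus \pi\Z$ that contains $\phi$. Put $\vartheta(\chi) = \arctan(\lambda/(2\sin\chi))$. Suppose that $\phi_0 \in (0,\pi)$ and $\phi_1, \ldots, \phi_n \notin \pi\Z$ satisfy
\begin{equation}\label{angles}
\begin{aligned}
h(\phi_1,\phi_0) &= a_1 \phi_0 + \vartheta(\phi_0), \\
h(\phi_{k+1},\phi_k) &= a_{k+1} \phi_k + h(\phi_{k-1},\phi_k), \qquad 1 \le k < n.
\end{aligned}
\end{equation}
We claim that at $E = 2\cos\phi_0$, each $M_k$ with $0 \le k \le n$ is conjugate in $\SL$ to $e^{\phi_k J}$.

Recall that for $A \neq \pm I$ with $|\tr A| \le 2$, the conjugacy class is determined by $\tr A$ and the sign of $A_{21} - A_{12}$. This settles $k = 0$. For the induction step, conjugate so that $M_k = e^{\phi_k J}$. By \eqref{comm} and \eqref{split}, $(M_{k-1})_+ = \varrho(\phi_k) e^{\beta J}$ for some $\beta$. The conjugacy class of $M_{k-1}$ forces $\beta \equiv h(\phi_{k-1},\phi_k)$ modulo $2\pi$, or $\beta \equiv \vartheta(\phi_0)$ if $k = 0$. Hence
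$$
(M_{k+1})_+ = \varrho(\phi_k) e^{(\beta + a_{k+1}\phi_k)J} = \varrho(\phi_k) e^{h(\phi_{k+1},\phi_k) J},
$$
which puts $M_{k+1}$ in the required class.

\textit{Step 3: Solving the recursion.} Let $\lambda \le 1$. On the set where $\phi$ and $\chi$ have distance at least $\delta$ from $\pi\Z$, the function $h(\phi,\chi) - \phi$ is $O(\lambda^2)$ and $\vartheta$ is $O(\lambda)$, together with their first derivatives. Put $\phi_k = q_k \phi_* + y_k$, where $|y_k| \le \delta$ and $y_{-1} = y_n = 0$. Then \eqref{angles} takes the form
$$
(Sy)_k := y_{k+1} - a_{k+1} y_k - y_{k-1} = F_k(y), \qquad 0 \le k < n,
$$
with $F$ continuous and $\|F\|_\infty \le C\lambda$.

Fix $i$, let $g_k = (2/3)^{|k-i|}$, and write $\|y\|_g^2 = \sum g_k y_k^2$. Since $|g_k - g_{k+1}| = \frac12 \min\{g_k,g_{k+1}\}$,
$$
-\sum_k g_k y_k (Sy)_k = \sum_k g_k a_{k+1} y_k^2 - \sum_k (g_k - g_{k+1}) y_k y_{k+1} \ge \tfrac12 \|y\|_g^2.
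$$
Thus $|y_i| \le \|y\|_g \le 2\|Sy\|_g \le 5 \|Sy\|_\infty$. For small $\lambda$, the map $S^{-1} F$ therefore sends the cube $[-\delta,\delta]^n$ into itself. Brouwer's theorem provides a solution.

\textit{Step 4: The derivative.} Near this solution, \eqref{angles} defines $\phi_1, \ldots, \phi_n$ as smooth functions of $\phi_0$. Their derivatives obey $\dot\phi_0 = 1$, $|\dot\phi_1| \le C a_1$, and
$$
|\dot\phi_{k+1}| \le (1 + C\lambda^2) \big( a_{k+1} |\dot\phi_k| + |\dot\phi_{k-1}| \big).
$$
So $|\dot\phi_n| \le C(1 + C\lambda^2)^n q_n$. Since $x_n(2\cos\phi_0) = 2\cos\phi_n$, Lemma~\ref{floquet} gives
$$
d_n \le 3\omega(s_n^2,E) \le \frac{3|x_n'(E)|}{|\sin\phi_n|} = \frac{3|\dot\phi_n|}{\sin\phi_0} \le C(1 + C\lambda^2)^n q_n. \qedhere
$$
\end{proof}

\section{A Duality and Reversal of the Continued Fraction}

Our aim in this section is to compare the numbers $D_k$ for different rotation numbers. The tool is the following observation. If the Bloch solution at a band edge is listed in the order in which the sites lie on the circle, it solves another Sturmian equation with the same coupling.

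Fix $n \ge 10$, and write $p/q = p_n/q_n$ and $V = v_{p/q,0}$. Thus $V(m) = 1$ exactly when $mp \bmod q \ge q - p$. Let $r \in (0,q)$ be the inverse of $p$ modulo $q$, and put $V^* = v_{r/q,0}$. We have $r \in \{q_{n-1}, q - q_{n-1}\}$, so that $2 \le r \le q - 2$. Also, $q \ge 89$.

\begin{prop}\label{dual}
Suppose $x_n(E) = 2\sigma$ with $\sigma = \pm 1$. There is a real solution $u$ of the equation with potential $\lambda V$ and energy $E$ such that $u(m+q) = \sigma u(m)$ and
$$
|x_n'(E)| = \sum_{m=1}^q u(m)^2.
$$
Moreover, for some $E^* \in \R$ and $\lambda^* = \pm\lambda$, the vectors $\zeta_j = (u(jr+1),u(jr))^T$ satisfy
\begin{alignat}{2}
|\det(\zeta_j,\zeta_{j+1})| &= \lambda, & \qquad -p \le j &< q - p - 1, \label{dualw}\\
\zeta_{j+1} + \zeta_{j-1} + \lambda^* V^*(j) \zeta_j &= E^* \zeta_j, & -p < j &< q - p - 1. \label{dualeq}
\end{alignat}
\end{prop}

\begin{proof}
All congruences are modulo $q$. From the definition of $V$,
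\begin{equation}\label{swap}
V(m+r) \neq V(m) \quad \text{if and only if} \quad m \equiv -r-1 \text{ or } m \equiv -r,
\end{equation}
and the letters at these two sites are different. Let $A_m$ be the transfer matrix across the sites $m+1, \ldots, m+r$, and $B_m$ the one across $m+r+1, \ldots, m+q$. The monodromy matrices $N_m = B_m A_m$ are mutually conjugate. If $m \not\equiv -r-1$, then by \eqref{swap} the words defining $N_m$ and $N_{m+r}$ differ by a transposition of two adjacent letters. Hence
\begin{equation}\label{ndiff}
\det(N_{m+r} - N_m) = -\lambda^2 \qquad (m \not\equiv -r-1).
\end{equation}

In particular $N_0 \neq \sigma I$, so $N_0 = \sigma I + \kappa \, \eta_0 \eta_0^T J$ with $\kappa = \pm 1$ and $\eta_0 \in \R^2 \setminus \{0\}$. Let $u$ be the solution with initial data $\eta_0$, and write $\eta_m = (u(m+1),u(m))^T$. Then $\eta_{m+q} = \sigma\eta_m$, and by conjugation
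$$
N_m = \sigma I + \kappa \, \eta_m \eta_m^T J \quad \text{for all } m.
$$
Formula \eqref{qrec} gives $x_n'(E) = \kappa \sum_{m=1}^q u(m)^2$. Equation \eqref{ndiff} becomes $\det(\eta_m,\eta_{m+r})^2 = \lambda^2$. This is \eqref{dualw}, since $jr \equiv -r-1$ means $j \equiv -p-1$. Furthermore,
$$
\tr B_0 = \tr(N_0 A_0^{-1}) = \sigma \tr A_0 + \kappa \, \eta_r^T J \eta_0.
$$
So $E^* = \tr A_0$ and $\lambda^* = \tr A_0 - \sigma \tr B_0$ satisfy $|\lambda^*| = \lambda$.

If $0 \le m \le q - r - 2$, then \eqref{swap} shows that $A_{m-r} = A_m$, and that the word defining $A_m$ is a cyclic permutation of the one defining $A_0$. Thus
$$
\eta_{m+r} + \eta_{m-r} = (A_m + A_m^{-1}) \eta_m = E^* \eta_m.
$$
If $-r \le m \le -2$, then in the same way $B_{m-r} = B_m$ and $\tr B_m = \tr B_0$. Thus
$$
\eta_{m+r} + \eta_{m-r} = \sigma (B_m^{-1} + B_m) \eta_m = (E^* - \lambda^*) \eta_m.
$$
For $m \equiv jr$, we have $V^*(j) = 0$ in the first case and $V^*(j) = 1$ in the second. The two omitted residues $m \equiv -1$ and $m \equiv -r-1$ correspond to $j \equiv -p$ and $j \equiv -p-1$. This proves \eqref{dualeq}.
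\end{proof}

The number $D_k$ depends only on $\lambda$ and on the string $\mathbf{a} = (a_1,\ldots,a_k)$. We write $f(\mathbf{a}) = \log D_k$, so that $f$ vanishes on the empty string, and we denote the reversal of $\mathbf{a}$ by $\mathbf{a}^R$.

\begin{prop}\label{super}
For all finite strings $\mathbf{a}, \mathbf{b}$ of positive integers,
$$
|f(\mathbf{b}) - f(\mathbf{b}^R)| \le C_\lambda, \qquad f(\mathbf{a}\mathbf{b}) \ge f(\mathbf{a}) + f(\mathbf{b}) - C_\lambda.
$$
\end{prop}

\begin{proof}
It suffices to show that
\begin{equation}\label{superrev}
f(\mathbf{a}\mathbf{b}) \ge f(\mathbf{a}) + f(\mathbf{b}^R) - C_\lambda.
\end{equation}
Indeed, the case of empty $\mathbf{a}$ gives the first assertion, and the second then follows.

Let $\mathbf{a} = (a_1,\ldots,a_k)$ and $\mathbf{b} = (a_{k+1},\ldots,a_n)$. For $n < 10$, \eqref{superrev} follows from Lemmas~\ref{step} and \ref{rho}, so let $n \ge 10$. Choose irrationals $\alpha$ and $\alpha^*$ whose expansions begin with $a_1,\ldots,a_n$ and $a_n,\ldots,a_1$, respectively. We mark the objects belonging to $\alpha^*$ with a star. By the standard identities for continuants,
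$$
p_n^*/q_n^* = q_{n-1}/q_n, \qquad q = q_n \ge q_k \, q_{n-k}^*.
$$
By (S3), $V^*$ is a shift of $\ldots s_n^* s_n^* \ldots$, possibly with the two letters exchanged. Subwords of $\ldots s_n s_n \ldots$ of length at most $q$ are admissible for $\alpha$, because $s_n^2$ is, and the same holds for $\alpha^*$. Put
$$
\ell = \lceil q_k/12 \rceil + 1, \qquad \ell^* = \lceil q_{n-k}^*/12 \rceil + 1.
$$
Since $q \ge 89$, we have $(\ell+1)\ell^* \le q/144 + q/6 + q/4 + 6 \le q/2$.

By Lemma~\ref{floquet}(c), there is a band edge $E$ with $|x_n'(E)| \le d_n$. Take $u$ and $\zeta_j$ from Proposition~\ref{dual}, and let $y_j = V(jr+1) \ldots V(jr+\ell)$. By \eqref{swap}, $y_{j+1} \neq y_j$ for at most $\ell+1$ residues $j$, one of which is $j \equiv q-p-1$. So $\{-p, \ldots, q-p-1\}$ splits into at most $\ell + 1$ intervals $I$ on which $y_j$ is a fixed word $y_I$. The intervals with $|I| \ge \ell^*$ contain at least $q/2$ points in total. For each of them, \eqref{dualw}, \eqref{dualeq}, and \eqref{binet}, together with the symmetries of $\omega$, show that $Y_I = \sum_{j \in I} \zeta_j \zeta_j^T$ satisfies
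$$
\sqrt{\det Y_I} \ge \lambda \, \rho^*(\ell^*) \, |I|.
$$
As $jr$ runs through all residues modulo $q$, we conclude from \eqref{mink} that
$$
\ell \, |x_n'(E)| = \sum_{j} \zeta_j^T Q(y_j) \zeta_j = \sum_I \tr \big( Q(y_I) Y_I \big) \ge 2 \, \ell\rho(\ell) \cdot \lambda \rho^*(\ell^*) \, \frac{q}{2}.
$$
Hence $D_n \ge \lambda \rho(\ell) \rho^*(\ell^*) \ge c_\lambda D_k D_{n-k}^*$ by Lemma~\ref{rho}. This is \eqref{superrev}.
\end{proof}

\section{The Front of the Wavepacket}

We now show that the numbers $D_k$ determine the position of the front at every phase. For $L \in \N$ and $t > 0$, define
$$
\tau(L) = L D_k \quad (q_k \le L < q_{k+1}), \qquad R(t) = \min\{ L \in \N : \tau(L) \ge t \}.
$$
If $L \le L'$, the interval $(L,L']$ contains at most $2\log_2(L'/L) + 2$ of the $q_k$. So Lemmas~\ref{step} and \ref{rho} give
\begin{equation}\label{taugrowth}
c_\lambda \frac{L'}{L} \le \frac{\tau(L')}{\tau(L)} \le C_\lambda \Big( \frac{L'}{L} \Big)^{C_\lambda}.
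\end{equation}
Also $\tau(1) = 1$ and $\tau(L) \ge 2L/3$. It follows that for large $t$ and $L$,
\begin{equation}\label{inverse}
t \le \tau(R(t)) \le C_\lambda t, \qquad c_\lambda L \le R(\tau(L)) \le L, \qquad t^{c_\lambda} \le R(t) \le 2t.
\end{equation}
In this section, the meaning of ``large'' may depend on $\lambda$ and $\alpha$, but not on $\theta$.

The upper bound iterates a variation of parameters estimate of the kind used in \cite{jl,kkl}.

\begin{prop}\label{upper}
For large $T$ and $t$, every $\theta$, and every $N \ge 0$,
$$
\langle P(N,\cdot) \rangle_T \le 8 \cdot 2^{-N/(36 R(T))}, \qquad P(N,t) \le C \sqrt{t} \, 2^{-N/(72 R(t))}.
$$
\end{prop}

\begin{proof}
Let $L = R(T)$ and use the notation of Lemma~\ref{words}. By Lemma~\ref{floquet}(b), for every real $E$,
$$
\omega(w_L,E) \ge \Big\lfloor \frac{m+1}{2} \Big\rfloor \frac{d_k}{3} \ge \frac{\tau(L)}{9}.
$$
By Lemma~\ref{words}(a), every admissible word of length $36L$ therefore has $\omega \ge T$.

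Fix $E$. Let $u = (H - E - i/T)^{-1} \delta_1$ and $S(n) = \sum_{j > n} |u(j)|^2$. Multiplying the equation for $u$ by $\bar u$ and summing gives
\begin{equation}\label{current}
\mathrm{Im} \big( u(n+1) \overline{u(n)} \big) = -S(n)/T, \qquad n \ge 1.
\end{equation}
We claim that $S(n + 36L) \le S(n)/2$ for $n \ge 1$.

By \eqref{binet} and continuity, there are weights $g = (1,\ldots,1,s,0,\ldots,0)$ on the sites $n+1, \ldots, n+36L$, with $0 \le s \le 1$, such that
$$
\sum_{l < j} g_l g_j W(l,j)^2 = T^2.
$$
Here $W$ is taken at the real energy $E$. Write $\|u\|_g^2 = \sum g_j |u(j)|^2$. Let $u_0$ be the solution at energy $E$ that agrees with $u$ at $n$ and $n+1$. Then
$$
u(j) = u_0(j) + \frac{i}{T} \sum_{n < l < j} W(l,j) u(l), \qquad j > n.
$$
If $g_j > 0$, then $g_l = 1$ for all $l$ in this sum. So the Cauchy--Schwarz inequality gives $\|u - u_0\|_g \le \|u\|_g$, and hence $\|u_0\|_g \le 2\|u\|_g$.

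Next, let $\eta = (u(n+1),u(n))^T$. We have $\|u_0\|_g^2 = \tr(Q_g \, \mathrm{Re}(\eta\eta^*))$, where the weighted Gram matrix $Q_g$ has determinant $T^2$ by the Cauchy--Binet formula. By \eqref{current}, $\mathrm{Re}(\eta\eta^*)$ has determinant $(S(n)/T)^2$. So \eqref{mink} gives $\|u_0\|_g^2 \ge 2S(n)$. Therefore
$$
S(n) - S(n + 36L) \ge \|u\|_g^2 \ge S(n)/2,
$$
as claimed.

The same argument applies to the left of the origin. By iteration,
$$
\sum_{|j| > N} |u(j)|^2 \le 8 \cdot 2^{-N/(36L)} \|u\|^2
$$
for every $E$. The first bound now follows from Parseval's identity,
$$
\langle |\psi_t(j)|^2 \rangle_T = \frac{1}{\pi T} \int_\R |u(j)|^2 \, dE.
$$

For the second bound, note that $|\partial_t P(N,t)| \le 4$, since the commutator of $H$ with a characteristic function has norm at most $4$. Thus $P(N,\cdot) \ge P(N,t)/2$ on an interval of length $P(N,t)/8$ starting at $t$. It follows that $P(N,t)^2 \le C t \, \langle P(N,\cdot) \rangle_t$.
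\end{proof}

Damanik and Tcheremchantsev \cite{dt1} showed that polynomial bounds on transfer matrices at a single energy imply time-averaged lower bounds. We also work at a single energy. To avoid the time average, we differentiate an eigenfunction expansion many times.

\begin{prop}\label{lower}
For every $\varepsilon > 0$, there is $A < \infty$ such that for large $t$ and every $\theta$,
$$
P(t^{-\varepsilon} R(t), t) \ge t^{-A}.
$$
\end{prop}

\begin{proof}
Put $R = R(t)$, $L = \lfloor t^{-\varepsilon} R \rfloor$, and $L' = R \lceil \log^2 t \rceil$. We may decrease $\varepsilon$, so by \eqref{inverse} we assume that $\varepsilon < 1$ and that $L \to \infty$ as $t \to \infty$.

Let $q_k \le L' < q_{k+1}$, and let $E$ be a zero of $x_k$ with $|x_k'(E)| = d_k$. Then $|E| \le 2 + \lambda$. By Lemma~\ref{floquet}(a), \eqref{taugrowth}, and \eqref{inverse},
$$
\omega(w_{L'},E) \le \tau(L') \le t^{1 + \varepsilon/4}.
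$$
By Lemma~\ref{words}(a), the word $w_{L'}$ is admissible and contains at least $\lfloor L'/(4L) \rfloor \ge t^\varepsilon$ disjoint copies of $w_L$. Hence $\omega(w_L,E) \le t^{1 - 3\varepsilon/4}$.

Let $u(\cdot,z)$ be the solution of $Hu = zu$ with $u(0) = 0$ and $u(1) = 1$. Lemma~\ref{perturb} and Lemma~\ref{words}(b) give, for large $t$,
\begin{alignat}{2}
|u(n,z)| &\le t^5 & &\text{if } |n| \le L, \ |z - E| \le t^{-1+\varepsilon/2}, \label{near}\\
|u(n,z)| &\le t^{6(1 + |n|/L')} \qquad & &\text{if } n \in \Z, \ |z - E| \le t^{-2}. \label{far}
\end{alignat}

For every $l \ge 0$, we have $\sum_n u(n,z) (H^l\delta_1)(n) = z^l$. The vector $H^l \delta_1$ is supported in $|n-1| \le l$, and $u$ grows at most exponentially. So we may sum the exponential series and obtain
$$
\sum_n u(n,z) \psi_t(n) = e^{-itz},
$$
with locally uniform convergence in $z$. Differentiating $j = \lceil 14/\varepsilon \rceil$ times at $z = E$ yields
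$$
t^j \le \sum_n |\partial_z^j u(n,E)| \, |\psi_t(n)|.
$$
We split the sum into three parts and use Cauchy's estimates.

By \eqref{near}, the terms with $|n| \le L$ contribute at most $j! \, (2L+1) \, t^{5 + j - j\varepsilon/2}$, which is less than $t^j/3$ for large $t$.

For $|n| > L'$, Proposition~\ref{upper} gives $|\psi_t(n)| \le C t^{1/4} 2^{-|n|/(144R)}$. Moreover, $t^{6|n|/L'} \le 2^{|n|/(288R)}$ for large $t$. By \eqref{far}, these terms contribute at most $C j! \, t^{2j+8} \, 2^{-(\log t)^2/288}$, which tends to zero.

By \eqref{far} again, the terms with $L < |n| \le L'$ contribute at most
$$
j! \, t^{2j+12} (2L')^{1/2} P(L,t)^{1/2} \le t^{2j+13} P(L,t)^{1/2}.
$$
This last quantity must be at least $t^j/3$, which proves the proposition.
\end{proof}

\section{Computation of the Transport Exponents}

It remains to combine the results of the last three sections.

\begin{proof}[Proof of Theorem~\ref{main}.]
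By Proposition~\ref{gain}, Proposition~\ref{weak} (for $\lambda \le \lambda_0$), and Lemma~\ref{step} (for $\lambda > \lambda_0$), we have for all large $k$
\begin{equation}\label{dk}
c \, k \log(1+\lambda^2) \le \log D_k \le C k \log(1+\lambda^2).
\end{equation}
Since $\log d_k / \log q_k = 1 + \log D_k / \log q_k$, this proves (b).

We turn to (a). By \eqref{inverse}, the functions $\log R(t)/\log t$ and $\log L/\log\tau(L)$ have the same limit points at infinity. For large $k$, the second one increases on $q_k \le L < q_{k+1}$. It starts at $\log q_k/\log d_k$ and stays below
$$
\frac{\log q_{k+1}}{\log q_{k+1} + \log D_k} = \frac{\log q_{k+1}}{\log d_{k+1}} + o(1).
$$
Here we used $|\log D_{k+1} - \log D_k| \le C_\lambda$, which holds by Lemmas~\ref{step} and \ref{rho}. Therefore
\begin{equation}\label{rexp}
\limsup_{t \to \infty} \frac{\log R(t)}{\log t} = \gamma^+, \qquad \liminf_{t \to \infty} \frac{\log R(t)}{\log t} = \gamma^-.
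\end{equation}

For $\nu, \varepsilon > 0$ and large $t$, Propositions~\ref{upper} and \ref{lower} give
$$
t^{-A - \nu\varepsilon} R(t)^\nu \le \sum_n |n|^\nu |\psi_t(n)|^2 \le 2 \big( R(t) \log^2 t \big)^\nu,
$$
where $A$ does not depend on $\nu$. Up to constants, the time-averaged moment obeys the same bounds with $T$ in place of $t$. For the upper bound, use the first estimate of Proposition~\ref{upper}. For the lower bound, integrate over $T \le t \le 2T$ and use that $R$ is non-decreasing. Letting $t \to \infty$, then $\nu \to \infty$, and finally $\varepsilon \to 0$, we obtain $\alpha_u^\pm = \tilde\alpha_u^\pm = \gamma^\pm$ from \eqref{rexp}.

If $\gamma > \gamma^+$, then \eqref{confine} follows from \eqref{rexp} and Proposition~\ref{upper}. If $\gamma < \gamma^+$, then Proposition~\ref{lower} gives $P(t^\gamma,t) \ge t^{-A}$ along a sequence of times tending to infinity.
\end{proof}

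\begin{proof}[Proof of Theorem~\ref{typical}.]
By Lemmas~\ref{step} and \ref{rho}, deleting the last entry of a string changes $f$ by at most $C_\lambda$. By the reversal symmetry in Proposition~\ref{super}, the same is true for the first entry. Deleting $a_1$ changes $\log q_k$ by at most $\log(a_1+1)$. Hence $\gamma^\pm$ are invariant under the Gauss map.

By Proposition~\ref{super}, the functions $\alpha \mapsto f(a_1,\ldots,a_k) - C_\lambda$ form a superadditive sequence over the Gauss map, and they are $O(k)$ uniformly in $\alpha$. The Gauss measure is ergodic and equivalent to Lebesgue measure. So Kingman's theorem \cite{ki} shows that $k^{-1} \log D_k$ converges almost everywhere to a constant $\Lambda(\lambda)$. By \eqref{dk}, $0 < \Lambda(\lambda) < \infty$. By L\'evy's theorem \cite[Chapter~3]{ew}, $k^{-1} \log q_k \to \pi^2/(12\log 2)$ almost everywhere. The theorem follows with
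$$
\gamma(\lambda) = \Big( 1 + \frac{12 \log 2}{\pi^2} \Lambda(\lambda) \Big)^{-1}. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{strong}.]
Let $\lambda > 20$. Choose $m_k$ pairwise non-adjacent indices $j \le k$ with $a_j = 1$. For each such $j \ge 2$, pass from $D_{j-2}$ to $D_j$ in one step by Lemma~\ref{step}, and use single steps elsewhere. This gives
$$
D_k \le (C\lambda)^{k - m_k + 1}.
$$

For the opposite bound we quote a known estimate. Every band of $\{|x_k| \le 2\}$ is a spectral generating band of order $k$ in the sense of Liu and Wen \cite{lw}; see \cite[proof of Proposition~2.3]{d}. By \cite[Section~3]{dglq}, such a band has length at most $48^k (a_1 \cdots a_k)^{-1} \lambda^{m_k - k}$. (There, $m_k$ is written as the sum of $\lceil l/2 \rceil$ over the lengths $l$ of the maximal runs of ones in $a_1, \ldots, a_k$.) Together with Lemma~\ref{floquet}(c) and $q_k \le 2^k a_1 \cdots a_k$, this gives
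$$
D_k \ge 96^{-k} \lambda^{k - m_k}.
$$
Since $k \le 2(k - m_k) + 1$, we conclude that
$$
\frac{1}{\gamma^+} - 1 = (\log\lambda + O(1)) \liminf_{k \to \infty} \frac{k - m_k}{\log q_k},
$$
and likewise for $\gamma^-$ with $\limsup$. The two formulas follow.

Up to an error of at most one, $m_k$ is the number of $j \le k$ for which the sequence $a_j, a_{j+1}, \ldots$ begins with a maximal run of ones of odd length. The numbers whose expansion begins with such a run are the irrationals in $(1/\varphi,1)$. This interval has Gauss measure $1 - \log_2\varphi$. By Birkhoff's theorem, $(k - m_k)/k \to \log_2\varphi$ for almost every $\alpha$. L\'evy's theorem now gives the value $\pi^2/(12\log\varphi)$.
\end{proof}

We close with two comments. First, for $\lambda > 20$ and $\alpha \in \mathcal{E}$, \cite[Proposition~2.3]{d} gives $d_k \ge ((\lambda-8)/3)^{(k-1)/2}$. Inserting this in the definition of $\gamma^+$ yields the inequality $\gamma^+ \le p(\lambda,\alpha)/3$ stated in Remark~(a).

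Second, the proof of Theorem~\ref{typical} applies to any ergodic invariant probability measure of the Gauss map for which $\log a_1$ is integrable. Taking measures on periodic orbits and using the invariance of $\gamma^\pm$, we see that $0 < \gamma^- = \gamma^+ < 1$ for every quadratic irrational and every $\lambda > 0$.

\end{document}
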